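\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\dc}{d_{\rm crit}}
\newcommand{\lo}{\underline{\chi}}
\newcommand{\up}{\overline{\chi}}
\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\der}[2]{|(f^{#1})'(#2)|}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Negative and zero Lyapunov exponents]
{Negative and zero Lyapunov exponents\\ of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a rational map with any number of critical points, and with no
assumption on their orbits, we show that outside a set of Hausdorff
dimension zero every point of the Julia set is conical or has Lyapunov
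exponent zero. In particular, the exponent vanishes Lebesgue almost
everywhere on any Julia set other than the sphere. This was known for
unicritical polynomials. We bound the dimension of the set of points
with negative lower exponent by an explicit fraction of the hyperbolic
dimension, and compute the negative part of the spectrum for a class of
maps, showing that the bound is sharp. We also show that the points with
negative upper exponent form a set of packing dimension zero, which
answers a question of Gelfert, Przytycki and Rams.
\end{abstract}

\maketitle

\section{Introduction}

The Julia set of a rational map is the place where nearby orbits
separate, and one expects that derivatives do not decay exponentially
there. For typical points of invariant measures this is a theorem of
Przytycki \cite{Prz93}. For individual points it is false, since one
close approach to a critical point can cancel all the expansion gained
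before. The problem is to determine how often this happens. Ergodic
theorems give no answer when size is measured by area or by dimension.

Positive exponents are well understood. Gelfert, Przytycki and Rams
\cite{GPR10} computed the Hausdorff dimension of their level sets (see
\cite{GPRR13} for exceptional maps). In the presence of critical points
in the Julia set they obtained only a lower estimate at the exponent
zero. They left open the size of the level set of $-\infty$ when there
are several such critical points, and the question of which points have
a lower exponent below the exponents of all invariant measures.
Julia sets of polynomials can have positive area \cite{AviLyu22,BufChe12}.
Levin, Przytycki and Shen \cite{LPS16} proved that for a polynomial
$z^d+c$ the exponent is zero at almost every point of the Julia set.
For arbitrary polynomials they proved that the upper exponent is
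non-positive almost everywhere. The opposite inequality rests on the slow
recurrence of almost every point, which they established in the
unicritical case. Weinstein \cite{Wei20} treated general holomorphic
maps, for orbits which do not accumulate on the singular set.
As far as we know, the almost everywhere statement has remained open for
maps with several critical points.

In this paper we prove it for all rational maps, and strengthen it to
statements on dimension. Let $f\colon\CC\to\CC$ be a rational map of
degree $d\geq2$ and $J$ its Julia set. Distances and derivatives are
taken in the spherical metric, scaled so that $\CC$ has diameter $1$.
For $x\in J$ put
$$\lo(x)=\liminf_{n\to\infty}\frac1n\log\der{n}{x}
\ \text{ and }\
\up(x)=\limsup_{n\to\infty}\frac1n\log\der{n}{x},$$
and write $\chi(x)$ when the two agree. Let $\mathcal C$ be the set of
critical points in $J$, and $\dc(x)$ the distance from $x$ to
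$\mathcal C$, with $\dc\equiv1$ if $\mathcal C=\emptyset$. A point $x$ is
\emph{slowly recurrent} if $(1/n)\log\dc(f^nx)\to0$.

\begin{theorema}
Let $f$ be any rational map of degree at least two. Lebesgue almost
every $x\in J$ is slowly recurrent and satisfies $\lo(x)\geq0$.
If $J\neq\CC$, then $\chi(x)=0$ for Lebesgue almost every $x\in J$.
\end{theorema}

Latt\`es maps show that the last assertion needs $J\neq\CC$. Combined
with the classification of Fatou components, Theorem A shows that for
every polynomial the Lyapunov exponent exists at almost every point of
the plane, and is zero almost everywhere outside the attracting basins.

The set on which the exponent fails to vanish can be located more
precisely. Given $r>0$, call $m\geq0$ an \emph{$r$-conical time} of $x$
if $f^m$ maps a neighborhood of $x$ univalently onto the disc
$B(f^mx,r)$. A point $x\in J$ is \emph{conical} if it has infinitely many
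$r$-conical times for some $r>0$. Let $t_0$ be the \emph{hyperbolic
dimension} of $f$, the supremum of the Hausdorff dimensions of compact
invariant expanding sets. Set $\mathcal L(0)=\{x\in J\colon\chi(x)=0\}$.

\begin{theoremb}
Outside a set of Hausdorff dimension zero, every point of $J$ is conical
or belongs to $\mathcal L(0)$. Consequently,
$$\dim_HJ=\max\{t_0,\dim_H\mathcal L(0)\}.$$
\end{theoremb}

Non-conical points with $\up>0$ were shown to be negligible in
\cite{GPR10}. The new part of Theorem B concerns those with $\lo<0$.
The theorem also determines the Lyapunov spectrum at zero. Let
$\mathcal M$ be the set of invariant Borel probability measures on $J$.
For $\mu\in\mathcal M$ let $h(\mu)$ be its entropy and
$\chi(\mu)=\int\log|f'|d\mu$. Suppose $f$ is non-exceptional in the sense
of \cite{GPR10}. By \cite[Theorem 2]{GPR10}, $\mathcal L(0)$ is empty if
$\inf_\mu\chi(\mu)>0$, and has dimension at least $t_0$ otherwise. In the
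second case Theorem B gives $\dim_H\mathcal L(0)=\dim_HJ$. This number can
exceed $t_0$ \cite{AviLyu22}.

We turn to negative exponents. Let $\ell_c$ be the local degree of $f$ at
$c$, and set
$$D=\prod_{c\in\mathcal C}\ell_c\quad\text{and}\quad
F(\alpha)=\sup_{\mu\in\mathcal M}\frac{(D-1)h(\mu)}{D\chi(\mu)-\alpha}
\quad\text{for }\alpha<0.$$

\begin{theoremc}
For any rational map of degree at least two:
\begin{itemize}
\item[(a)] $\dim_H\{x\in J\colon\lo(x)\leq\alpha\}\leq F(\alpha)$ for
every $\alpha<0$;
\item[(b)] $\dim_H\{x\in J\colon\lo(x)<0\}\leq(1-1/D)t_0$;
\item[(c)] the set $\{x\in J\colon\up(x)<0\}$ has packing dimension zero.
\end{itemize}
\end{theoremc}

By (c), the level set of $-\infty$ has packing dimension zero, which
answers the question in \cite{GPR10} on its size. Item (b) goes beyond the
zero area statement of \cite{LPS16} already for quadratic polynomials:
the set where $\lo<0$ has dimension at most $1$, even if $J$ has positive
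area.

Our final theorem shows that these bounds are attained. Following an idea
in \cite{LyuMin97}, call $c\in J$ \emph{weakly conical} if there are
integers $k_j\geq0$ and positive numbers $\rho_j\to0$ such that, in a
holomorphic coordinate centered at $c$, the maps
$u\mapsto f^{k_j}(\rho_ju)$ converge uniformly near $0$ to a non-constant
map. This holds if an iterate of $c$ is conical. It holds at every point
of $J$ for topological Collet-Eckmann maps \cite{PRS03}, where discs of a
fixed radius pull back with bounded degree infinitely often along each
orbit in $J$.

\begin{theoremd}
Assume that $\mathcal C$ is contained in $\{f^nc\colon n\geq0\}$ for a
weakly conical point $c\in\mathcal C$. Then
$$\dim_H\{x\in J\colon\lo(x)=\alpha\}=F(\alpha)
\quad\text{for every }\alpha<0,$$
and equality holds in Theorem C(b).
\end{theoremd}

For example, for a Collet-Eckmann quadratic polynomial with its critical
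point in $J$, the set where $\lo<0$ has dimension $t_0/2$. For $1-2/z^2$,
whose critical orbit is $0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$, one has
$D=4$ and the dimension is $3/2$.
\medskip

\noindent{\it Remark.}
We do not claim equality in Theorem C(a) without the hypothesis of
Theorem D. Nor do we compute the dimension of the sets on which $\lo$ and
$\up$ are both prescribed, another question raised in \cite{GPR10}.
\medskip

Our starting point is Takahasi's work on the Lyapunov spectrum of
H\'enon-like maps \cite{Tak14}. He sorts orbits by the speed of their
approach to a critical set, and shows that an exponentially deep return
makes the derivative collapse, so that the exponent cannot exist. This
allows him to discard such orbits and to treat the others with
horseshoes. Here the discarded orbits are the object of study. We need a
quantitative converse of his observation, and the argument has three
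parts:

\begin{itemize}
\item show that any loss of derivative requires a deep return, with the
optimal relation between the loss and the depth (Sect.\ref{chains} and
Sect.\ref{loss});

\item cover the points with deep returns by discs around preimages of a
few points, and count these preimages (Sect.\ref{approx} to
Sect.\ref{deep});

\item produce points with a given lower exponent by inserting deep
returns between long stays in a horseshoe (Sect.\ref{horse} and
Sect.\ref{cantor}).
\end{itemize}

The difficulty with several critical points lies in the first part,
because an orbit may alternate between them at unrelated depths. We
surround the orbit by a chain of discs and inflate the discs. Whenever a
critical point is met twice, we delete the part of the chain in between.
The new chain does not follow the original orbit, but its degree is at
most $D$. The fact that a small disc around a critical point in $J$
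cannot be mapped into itself was exploited in \cite{Prz93,DPU96}, and
telescopes of discs along an orbit are the main tool of \cite{LPS16}. The
counting in the second part adapts a pullback construction of
\cite{PRS03,GPR10}. The third part follows the concatenation in
\cite{Tak14}, and is related to shrinking target problems
\cite{HilVel95,Ji26}.

Sect.2 contains these constructions and the results we quote. The
theorems are deduced from them in Sect.3.

\section{Preliminaries}

\subsection{Constants and notation}\label{const}
We write $|x-y|$ for the spherical distance and $\|f'\|=\sup|f'|\geq1$.
The letter $C$ stands for positive constants which may depend on $f$ and
on parameters already fixed, but not on points or on the number of
iterates.

Fix $\delta_0\in(0,1/4)$ and $K\geq1$ such that the discs
$B(c,2\delta_0)$, $c\in\mathcal C$, are pairwise disjoint and
\begin{equation}\label{local}
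K^{-1}|z-c|^{\ell_c-1}\leq|f'(z)|\leq K|z-c|^{\ell_c-1}
\quad\text{for }z\in B(c,2\delta_0).
\end{equation}
With $K_1=2^dK$ it follows that
\begin{equation}\label{image}
fB(c,2r)\subset B(fc,K_1r^{\ell_c})\quad\text{for }r\leq\delta_0.
\end{equation}

Let $J'$ be the set of points of $J$ whose forward orbits contain no
critical point. The set $J\setminus J'$ is countable. For $n\geq1$ define
$$H_n(x)=\max_{0\leq k<n}\der{k}{x}\quad(x\in J),\qquad
A_n(x)=\max_{0\leq k<n}\frac{\der{k}{x}}{\dc(f^kx)}\quad(x\in J').$$
Then $1\leq H_n\leq A_n$. The ratio $A_n/H_n$ will be our measure of the
depth of returns.

\subsection{Pressure and conical points}\label{facts}
For $s\geq0$ let
$$P(s)=\sup\{h(\mu)-s\chi(\mu)\colon\mu\in\mathcal M\}.$$
We use the following known facts.

\begin{itemize}
\item[(P1)] $\chi(\mu)\geq0$ for all $\mu\in\mathcal M$ \cite{Prz93}. Hence
$P$ is continuous and non-increasing, with $P(0)=\log d$. Its smallest
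zero is $t_0\in(0,2]$ \cite{Prz99,PRS04}.

\item[(P2)] For $s>0$ and all $y$ outside a set of Hausdorff dimension
zero,
$$\limsup_{m\to\infty}\frac1m\log\sum_{w\in f^{-m}y}\der{m}{w}^{-s}=P(s)$$
\cite{Prz99,PRS04}.

\item[(P3)] The set of conical points has Hausdorff dimension $t_0$
\cite{McM00}. It has zero area if $J\neq\CC$, since by Koebe's theorem a
conical point is not a density point of the nowhere dense set $J$.
\end{itemize}

Koebe's theorems apply in the spherical metric, with uniform constants,
to all univalent branches of $f^{-m}$ on sufficiently small discs.
Indeed, fix two cycles of period at least three. A small disc misses one
of them, and then so does its image under the branch.

For $b>0$ let $s_b$ be the unique solution of $P(s)=sb$. Equivalently,
$$s_b=\sup_{\mu\in\mathcal M}\frac{h(\mu)}{\chi(\mu)+b}.$$
By (P1), $0<s_b<t_0$, the function $b\mapsto s_b$ is continuous, and
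$s_b\to t_0$ as $b\to0$. Note that
\begin{equation}\label{Fs}
F(\alpha)=(1-1/D)\,s_{|\alpha|/D}.
\end{equation}

\subsection{Frequency of returns}
Close approaches to critical points are sparse along every orbit in $J$.

\begin{lemma}\label{sparse}
For every $N\geq1$ there is $\delta_N\in(0,\delta_0)$ such that for all
$x\in J$ and $n\geq1$, at most $2d(n/N+1)$ of the times $0\leq i<n$ have
$f^ix$ at distance less than $\delta_N$ from a critical point of $f$.
\end{lemma}
\begin{proof}
There are fewer than $2d$ critical points. Those outside $J$ are at a
positive distance from $J$. A point $c\in\mathcal C$ is not periodic, so
for small $\delta$ we have $f^jB(c,\delta)\cap B(c,\delta)=\emptyset$ for
$1\leq j\leq N$.
\end{proof}

\subsection{Chains of discs}\label{chains}
In this subsection $\eta>0$ and $\delta\in(0,\delta_0)$ are fixed. For
$z\in J$ put
$$g(z)=\begin{cases}
2K_1|z-c|^{\ell_c-1}&\text{if $|z-c|<\delta$ for some $c\in\mathcal C$};\\
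e^\eta|f'(z)|&\text{otherwise.}\end{cases}$$
By compactness there is $r_*\in(0,\delta)$ such that $|f'|\leq g(z)$ on
$B(z,r_*)$ whenever $z\in J$ and $\dc(z)\geq\delta$. If $\dc(z)<\delta$,
then \eqref{local} gives $|f'|\leq g(z)$ on $B(z,\dc(z))$. Hence
\begin{equation}\label{linear}
fB(z,r)\subset B(fz,g(z)r)\quad\text{for $z\in J$ and
$0<r\leq\min\{r_*,\dc(z)\}$.}
\end{equation}
Set
$$a=\tfrac12\inf\{\diam f^kB(z,r_*)\colon z\in J,\ k\geq0\}.$$
Then $a>0$. Indeed, every $B(z,r_*)$ contains one of finitely many discs
centered in $J$, and all sufficiently high iterates of such a disc
contain $J$.

\begin{definition}
{\rm Let $n\geq1$, $z_0,\ldots,z_n\in J$ and $r_0,\ldots,r_n>0$, with
$r_i\leq r_*$ for $i<n$. An index $i<n$ is \emph{free} if $r_i<\dc(z_i)$.
Otherwise there is a unique $c\in\mathcal C$ with $|z_i-c|\leq r_i$, and
$i$ is \emph{critical with label $c$}. The sequence $(z_i,r_i)_{i=0}^n$ is
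a \emph{chain} of length $n$ if:
\begin{itemize}
\item[(F)] $z_{i+1}=fz_i$ and $r_{i+1}\geq g(z_i)r_i$ for each free $i$;
\item[(C)] $r_{i+1}\geq|z_{i+1}-fc|+K_1r_i^{\ell_c}$ for each critical $i$
with label $c$.
\end{itemize}}
\end{definition}

The centers need not form an orbit. Write $B_i=B(z_i,r_i)$. If $i$ is
critical with label $c$, then \eqref{image} gives
\begin{equation}\label{critstep}
B_i\subset B(c,2r_i)\quad\text{and}\quad fB(c,2r_i)\subset B_{i+1}.
\end{equation}
Together with \eqref{linear}, this shows $fB_i\subset B_{i+1}$ for all
$i<n$.

\begin{lemma}\label{chain}
Every chain satisfies $r_n\geq ar_0^D$.
\end{lemma}
\begin{proof}
Call a chain \emph{bad} if $r_n<ar_0^D$. In a bad chain,
\begin{equation}\label{small}
r_i<r_*\quad\text{for every }i<n.
\end{equation}
Otherwise $B_n\supset f^{n-i}B(z_i,r_*)$ for some $i$, and so
$r_n\geq a\geq ar_0^D$.

Suppose bad chains exist. Among those of minimal length, take one with
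the largest number of critical indices.

We claim that its critical indices have distinct labels. Suppose $p<q$
both have the label $c$. If $r_q\leq r_p$, then by \eqref{critstep},
$$f^{q-p}B(c,2r_p)\subset B_q\subset B(c,2r_p).$$
Montel's theorem then gives $c\notin J$, which is false. So $r_p<r_q$, and
(C) at the index $q$ yields
$$r_{q+1}\geq|z_{q+1}-fc|+K_1r_p^{\ell_c}.$$
Therefore deleting the terms $p+1,\ldots,q$ leaves a chain. It has the same
first and last radii, so it is a shorter bad chain. This proves the claim.

Define $e_0=1$, $e_{i+1}=e_i$ if $i$ is free, and $e_{i+1}=\ell_ce_i$ if
$i$ is critical with label $c$. By the claim, $e_n\leq D$. Let $\lambda$ be
the smallest number such that $\lambda^{e_i}r_i=r_*$ for some $i<n$, or
$\lambda^{e_i}r_i=\dc(z_i)$ for some free $i$. By \eqref{small},
$\lambda>1$. Put $\tilde r_i=\lambda^{e_i}r_i$.

We check that $(z_i,\tilde r_i)_{i=0}^n$ is a chain. We have
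$\tilde r_i\leq r_*$ for $i<n$. A critical index keeps its label, and
multiplying (C) by $\lambda^{\ell_ce_i}\geq1$ shows that (C) persists. For
an index which was free we have $\tilde r_{i+1}\geq g(z_i)\tilde r_i$. This
is (F) if the index is still free. If it has become critical with label
$c$, then $|z_i-c|=\tilde r_i<\delta$, and
$$\tilde r_{i+1}\geq2K_1\tilde r_i^{\,\ell_c}
\geq|fz_i-fc|+K_1\tilde r_i^{\,\ell_c},$$
which is (C).

The new chain is bad, because
$\tilde r_n\leq\lambda^Dr_n<a\tilde r_0^{\,D}$. By the choice of $\lambda$,
it either violates \eqref{small} or has more critical indices than the old
one. Both are impossible.
\end{proof}

\subsection{Loss of derivative}\label{loss}
The following estimate is the main tool of the paper.

\begin{prop}\label{key}
For every $\varepsilon>0$ there is $C>0$ such that for all $x\in J'$ and
$n\geq1$,
$$\der{n}{x}\geq C^{-1}e^{-\varepsilon n}\frac{H_n(x)^D}{A_n(x)^{D-1}}.$$
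\end{prop}
\begin{proof}
We use Sect.\ref{chains} with $\delta=\delta_N$. Put
$$Q=e^{\eta n}(2KK_1)^{2d(n/N+1)},$$
and choose $\eta$ small and $N$ large so that $Q^D\leq Ce^{\varepsilon n}$
for all $n$. Let $z_k=f^kx$ and $G_k=\prod_{i<k}g(z_i)$. By \eqref{local}
and Lemma \ref{sparse},
$$G_k\leq Q\der{k}{x}\quad\text{for }0\leq k\leq n.$$
Set $r_k=r_*G_k/(2QA_n(x))$. For $k<n$ we have $r_k\leq r_*\dc(z_k)/2$. So
$(z_k,r_k)_{k=0}^n$ is a chain all of whose indices are free. Since
$r_n=G_nr_0$, Lemma \ref{chain} gives $Q\der{n}{x}\geq ar_0^{D-1}$. Hence
\begin{equation}\label{key0}
\der{n}{x}\geq C^{-1}e^{-\varepsilon n}A_n(x)^{1-D}.
\end{equation}

Now take $m<n$ with $\der{m}{x}=H_n(x)$. Then
$A_{n-m}(f^mx)\leq A_n(x)/H_n(x)$. Apply \eqref{key0} to $f^mx$ and $n-m$,
and multiply by $\der{m}{x}$.
\end{proof}

If $\mathcal C=\{c\}$, then letting $x\to c$ in \eqref{key0} with $n$ fixed
gives $\lo(fc)\geq0$. This recovers the theorem of \cite{LPS16} on the
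critical value.

\subsection{Approximation by preimages}\label{approx}
A point with large $A_n$ is close to a preimage of one of polynomially
many points.

\begin{lemma}\label{net}
For every $\Lambda>1$ there are sets $Y_n\subset J$ with $\#Y_n\leq Cn^3$
and the following property. Let $x\in J'$ and
$1\leq A\leq\min\{A_n(x),\Lambda^n\}$. Then there are $0\leq k<n$, a disc
$B$ centered at $x$ of radius at most $1/A$, and a point
$w\in B\cap f^{-k}Y_n$ such that:
\begin{itemize}
\item[(a)] $H_{k+1}(w)\leq2H_n(x)$;
\item[(b)] $\diam f^jB\leq4\|f'\|/n$ for every $0\leq j\leq k$.
\end{itemize}
\end{lemma}
\begin{proof}
The gradient of $\log|f'|$ is at most a constant divided by the distance to
the critical points of $f$. So there is $C_0\geq1$ such that
\begin{equation}\label{lip}
\left|\log\frac{|f'(v)|}{|f'(z)|}\right|\leq C_0\frac{|v-z|}{\dc(z)}
\quad\text{if $z\in J\setminus\mathcal C$ and }|v-z|\leq\frac{\dc(z)}{C_0}.
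\end{equation}
Put $\kappa=(\log2)/(2C_0)$ and $B=B(x,\kappa/(nA))$. Let $k$ be the
smallest integer $\geq0$ with $\der{k}{x}\geq A\dc(f^kx)$. Since
$A\leq A_n(x)$, we have $k<n$. We claim that
\begin{equation}\label{dist}
\frac12\leq\frac{\der{j}{v}}{\der{j}{x}}\leq2
\quad\text{for $v\in B$ and $0\leq j\leq k$.}
\end{equation}
If this holds for all $i<j$, then for these $i$,
$$|f^iv-f^ix|\leq\frac{2\kappa\der{i}{x}}{nA}\leq\frac{2\kappa}{n}\dc(f^ix).$$
Summing \eqref{lip} over $i<j$ gives \eqref{dist} for $j$. So the claim
follows by induction.

Set $\sigma=\der{k}{x}/A\geq\dc(f^kx)$. The minimality of $k$ gives
$\der{j}{x}/A\leq\|f'\|$ for $j\leq k$. With \eqref{dist} this proves (b),
and it shows $\sigma\leq\|f'\|$. If $k=0$, then $\sigma=1/A$. If $k\geq1$,
then $A_k(x)<A$, and \eqref{key0} with $\varepsilon=1$ applies. In both
cases
$$C^{-1}e^{-n}\Lambda^{-Dn}\leq\sigma\leq\|f'\|.$$
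Thus $2^{-i-1}<\sigma\leq2^{-i}$ for an integer $i$ in a set of at most $Cn$
integers which is independent of $x$ and $A$. For each $i$ in this set take
a maximal $\kappa2^{-i}/(4n)$-separated subset of
$\{z\in J\colon\dc(z)\leq2^{-i}\}$. It has at most $Cn^2$ points. Let $Y_n$
be the union of these subsets.

There is $y\in Y_n$ with $|y-f^kx|<\kappa\sigma/(2n)$. By \eqref{dist}, the
geodesic from $f^kx$ to $y$ lifts under $f^k$ to a path in $B$ starting at
$x$. Let $w$ be its endpoint. Then (a) follows from \eqref{dist}.
\end{proof}

\subsection{Counting preimages}\label{count}
The next lemma says that, up to subexponentially many choices, a backward
orbit is determined by a univalent pullback of a disc of fixed size.

\begin{lemma}\label{code}
Let $\varepsilon>0$. For every sufficiently small $r>0$, every $y\in J$ and
$k\geq0$, there is a set $T(y,k)\subset\{0,\ldots,k\}\times J$ with
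$\#T(y,k)\leq Ce^{\varepsilon k}$ such that each $w\in f^{-k}y$ has an
$r$-conical time $m$ with $(m,f^mw)\in T(y,k)$.
\end{lemma}
\begin{proof}
Let $N$ be large. Take $r$ so small that for $j\leq N$, every component of
the preimage under $f^j$ of a disc of radius $r$ has diameter less than
$\delta_N$.

Given $w\in f^{-k}y$, write $z_i=f^iw$. We define $k=k_0>k_1>\cdots$ as
follows. Given $k_p$, let $W_i$ be the component of
$f^{-(k_p-i)}B(z_{k_p},r)$ containing $z_i$, for $0\leq i\leq k_p$. If no
$W_i$ with $i<k_p$ contains a critical point of $f$, then $k_p$ is an
$r$-conical time of $w$. In this case we stop and put $m=k_p$. Otherwise let
$k_{p+1}$ be the largest $i<k_p$ for which $W_i$ contains a critical point,
say $c$.

For this $i$, the set $W_{i+1}$ is the component of
$f^{-(k_p-i-1)}B(z_{k_p},r)$ containing $fc$, and $f^{k_p-i-1}$ is univalent
on it. So $z_{i+1}$ is determined by $z_{k_p}$, $k_p-i$ and $c$.
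Consequently, given $z_{k_p}$, $k_p$ and $k_{p+1}$, there are at most $2d^2$
possibilities for $z_{k_{p+1}}$.

At most $k/N$ steps have $k_p-k_{p+1}>N$. At each other step, $z_{k_{p+1}}$
is within $\delta_N$ of a critical point. By Lemma \ref{sparse} the number
of steps is at most $p_*=(2d+1)k/N+2d$. So the number of possible pairs
$(m,z_m)$ is at most
$$\sum_{p\leq p_*}\binom kp(2d^2)^p,$$
which is at most $Ce^{\varepsilon k}$ if $N$ is large enough.
\end{proof}

\begin{lemma}\label{sum}
For $s>0$ and $\varepsilon>0$ there is $C>0$ such that for all $y\in J$ and
$k\geq0$,
$$\sum_{w\in f^{-k}y}H_{k+1}(w)^{-s}\leq Ce^{k(\max\{P(s),0\}+\varepsilon)}.$$
\end{lemma}
\begin{proof}
Apply Lemma \ref{code} with $\varepsilon/2$ and a small $r$. Every non-empty
open subset of $J$ has positive Hausdorff dimension. So there is a finite
$r/2$-dense subset of $J$ consisting of points which satisfy (P2).

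Fix $(m,z)\in T(y,k)$ and a point $z'$ of this subset within $r/2$ of $z$.
Consider the points $w\in f^{-m}z$ for which $m$ is an $r$-conical time.
They correspond to distinct univalent branches of $f^{-m}$ on $B(z,r)$, and
hence to distinct preimages of $z'$. By Koebe's theorem and (P2), the sum of
$\der{m}{w}^{-s}$ over them is at most $Ce^{m(P(s)+\varepsilon/2)}$. Since
$H_{k+1}(w)\geq\der{m}{w}$, summing over $T(y,k)$ finishes the proof.
\end{proof}

\subsection{The size of the set of deep returns}\label{deep}
For $\theta\geq1$ and $b>0$ define
$$E(\theta,b)=\{x\in J'\colon A_n(x)\geq(H_n(x)e^{bn})^\theta
\text{ for infinitely many }n\}.$$

\begin{lemma}\label{Edim}
$\dim_HE(\theta,b)\leq s_b/\theta$.
\end{lemma}
\begin{proof}
Let $s>s_b$, and choose $\varepsilon>0$ with
$\max\{P(s),0\}+\varepsilon<sb$. Apply Lemma \ref{net} with
$\Lambda=(\|f'\|e^b)^\theta$ and $A=(H_n(x)e^{bn})^\theta$. It shows that
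each $x\in E(\theta,b)$ belongs, for infinitely many $n$, to one of the
discs
$$B\left(w,\left(2e^{-bn}/H_{k+1}(w)\right)^\theta\right),
\quad 0\leq k<n,\ w\in f^{-k}Y_n.$$
By Lemma \ref{sum}, for each $n$ the sum of the $(s/\theta)$-th powers of
their radii is at most
$$Cn^4e^{n(\max\{P(s),0\}+\varepsilon-sb)}.$$
This is summable in $n$. So $E(\theta,b)$ has zero $(s/\theta)$-dimensional
Hausdorff measure.
\end{proof}

\begin{lemma}\label{incl}
Let $x\in J'$.
\begin{itemize}
\item[(a)] If $\lo(x)\leq\alpha<0$, then $D\geq2$ and $x\in E(D/(D-1),b)$
for every $b\in(0,|\alpha|/D)$.
\item[(b)] If $x$ is not slowly recurrent, then $x\in E(1,b)$ for all small
$b>0$.
\item[(c)] If $(1/n)\log A_n(x)\to0$, then $\chi(x)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take $\varepsilon>0$ with $Db<|\alpha|-2\varepsilon$. For infinitely
many $n$ we have $\der{n}{x}\leq e^{(\alpha+\varepsilon)n}$. For large such
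$n$, Proposition \ref{key} gives
$$A_n(x)^{D-1}\geq C^{-1}H_n(x)^De^{(|\alpha|-2\varepsilon)n}
\geq(H_n(x)e^{bn})^D.$$
This is impossible if $D=1$, and is the desired inequality otherwise.

(b) There is $\gamma>0$ such that $\dc(f^nx)\leq e^{-\gamma n}$ for
infinitely many $n$. For these $n$ we have
$\der{n}{x}\leq e^{-\gamma n}A_{n+1}(x)$. Proposition \ref{key} with
$\varepsilon=\gamma/2$ then gives
$H_n(x)^D\leq Ce^{-\gamma n/2}A_{n+1}(x)^D$. Together,
$$H_{n+1}(x)\leq Ce^{-\gamma n/(2D)}A_{n+1}(x).$$
So $x\in E(1,b)$ for every $b<\gamma/(2D)$.

(c) We have $\der{n}{x}\leq A_{n+1}(x)$, so $\up(x)\leq0$. The inequality
$\lo(x)\geq0$ follows from \eqref{key0}.
\end{proof}

\begin{lemma}\label{noncon}
The set of non-conical points $x\in J'$ with
$\limsup_{n}(1/n)\log A_n(x)>0$ has Hausdorff dimension zero.
\end{lemma}
\begin{proof}
Fix $b>0$. It suffices to treat the set $X$ of non-conical $x\in J'$ with
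$A_n(x)\geq e^{bn}$ for infinitely many $n$. Let $\varepsilon>0$ and take
$r$ as in Lemma \ref{code}. Then $X=\bigcup_{l\geq0}X_l$, where $X_l$
consists of the points of $X$ with no $r/2$-conical time greater than $l$.

Let $x\in X_l$, and let $n$ satisfy $A_n(x)\geq e^{bn}$ and
$4\|f'\|/n<r/2$. Lemma \ref{net} with $\Lambda=e^b$ and $A=e^{bn}$ provides
$k$, $B$ and $w$. Put $y=f^kw\in Y_n$. Let $m$ be an $r$-conical time of $w$
with $(m,f^mw)\in T(y,k)$. By Lemma \ref{net}(b), $B$ is contained in the
component of $f^{-m}B(f^mw,r)$ containing $w$, and
$B(f^mx,r/2)\subset B(f^mw,r)$. So $m$ is an $r/2$-conical time of $x$, and
$m\leq l$.

For given $n$ there are therefore at most $Cd^ln^4e^{\varepsilon n}$
possibilities for $w$, and $|x-w|\leq e^{-bn}$. It follows that
$\dim_HX_l\leq\varepsilon/b$ for every $l$. Hence
$\dim_HX\leq\varepsilon/b$, and $\varepsilon$ is arbitrary.
\end{proof}

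\subsection{Horseshoes and connecting branches}\label{horse}
In this and the next subsection we assume the hypothesis of Theorem D. In
particular $D\geq2$. Let $\mu\in\mathcal M$ be ergodic with $h(\mu)>0$. By
Ruelle's inequality $\chi(\mu)>0$. Fix
$0<\varepsilon<\min\{h(\mu),\chi(\mu)\}$.

We use Katok's horseshoe theorem in the following form for rational maps
(see \cite[Theorem 11.6.1]{PU10} and its proof). There are a disc $\Delta$,
as small as we wish, integers $q\geq1$ and $M\geq2$, and univalent branches
$\varphi_1,\ldots,\varphi_M\colon2\Delta\to\Delta$ of $f^{-q}$ with pairwise
disjoint images, such that
\begin{equation}\label{katok}
M\geq e^{q(h(\mu)-\varepsilon)}\quad\text{and}\quad
e^{-q(\chi(\mu)+\varepsilon)}\leq|\varphi_i'|\leq
e^{-q(\chi(\mu)-\varepsilon)}.
\end{equation}
Here $2\Delta$ is the concentric disc of twice the radius. The limit set of
these contractions is a Cantor subset of $J$.

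We now add branches which pass close to all points of $\mathcal C$.

\begin{lemma}\label{connect}
There are $p\geq1$, numbers $\rho_j\to0$ in $(0,1)$, integers $p_j\geq p$
and univalent branches $\psi_j\colon2\Delta\to\Delta$ of $f^{-p_j}$ such
that, with constants independent of $j$:
\begin{itemize}
\item[(a)] $C^{-1}\rho_j\leq|\psi_j'|\leq C\rho_j<1$ on $\overline\Delta$;
\item[(b)] $\der{p}{w}\leq C\rho_j^{D-1}$ for $w\in\psi_j(\overline\Delta)$;
\item[(c)] for every $\eta>0$ there is $C_\eta>0$ such that
$\der{i}{w}\geq C_\eta^{-1}e^{-\eta i}\rho_j^{D-1}$ for
$w\in J'\cap\psi_j(\overline\Delta)$ and $0\leq i\leq p_j$.
\end{itemize}
\end{lemma}
\begin{proof}
The preimages of $c$ are dense in $J$, so one of them, $w_0$, lies in
$\Delta$. No point of $\mathcal C$ is periodic. Hence the orbit of $w_0$
meets no critical point before $c$, and meets each point of $\mathcal C$
exactly once. It follows that some iterate $f^p$ has local degree $D$ at
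$w_0$, and that $w_0$ is weakly conical. In a coordinate centered at $w_0$,
let $\Phi_j(u)=f^{k_j}(\rho_ju)$ converge to a non-constant map $\Phi$.
Necessarily $k_j\to\infty$.

Since $\Phi(0)\in J$ and $J$ has no isolated point, there is a non-critical
point $u_0$ of $\Phi$ with $\Phi(u_0)\in J$. So there is a disc $V$ around
$\Phi(u_0)$ on which, for large $j$, the map $\Phi_j$ has an inverse branch
with values near $u_0$ and with derivative bounded above and below
uniformly in $j$.

Take a point $\xi$ of the Cantor set which is not in the forward orbit of a
critical point. It has an iterated preimage in $V$, and the corresponding
inverse branch maps a neighborhood of $\xi$ univalently into $V$. This
neighborhood contains the image of $2\Delta$ under a long composition of the
$\varphi_i$. We obtain a univalent branch $\psi\colon2\Delta\to V$ of some
$f^{-l}$.

For large $j$ put $\psi_j=\rho_j\cdot(\Phi_j^{-1}\circ\psi)$ and
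$p_j=k_j+l$. Then (a) holds, and
$\psi_j(2\Delta)\subset B(w_0,C\rho_j)\subset\Delta$, which gives (b).

Let $w\in J'\cap\psi_j(\overline\Delta)$. For $i<p_j$, the map
$f^i\circ\psi_j$ is a univalent inverse branch on $2\Delta$ whose image
contains no critical point. By Koebe's theorem and (a),
$\dc(f^iw)\geq C^{-1}\rho_j\der{i}{w}$. Thus $A_{p_j}(w)\leq C/\rho_j$, and
(c) follows from \eqref{key0}.
\end{proof}

\subsection{Cantor sets with a prescribed lower exponent}\label{cantor}

\begin{lemma}\label{lower}
For every $\alpha<0$ there is a compact set $Z\subset J$ on which
$\lo=\alpha$, with
$$\dim_HZ\geq
\frac{(D-1)(h(\mu)-\varepsilon)}{D(\chi(\mu)+\varepsilon)-\alpha}.$$
\end{lemma}
\begin{proof}
Consider finite words $\omega=\omega_1\cdots\omega_n$ in the letters
$\varphi_i$ and $\psi_j$. The composition
$g_\omega=\omega_1\circ\cdots\circ\omega_n$ is a univalent branch on
$2\Delta$ of some $f^{-\tau(\omega)}$. Let $\sigma(\omega)\geq0$ be the
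value of $-\log|g_\omega'|$ at the center of $\Delta$, and put
$$u(\omega)=\sigma(\omega)-\alpha\tau(\omega).$$
By Koebe's theorem,
\begin{equation}\label{koebe}
\log\der{\tau(\omega)}{x}=\sigma(\omega)+O(1)
\quad\text{for }x\in g_\omega(\overline\Delta).
\end{equation}
Write $L_j=-\log\rho_j$. Starting from the empty word, we generate
\emph{admissible} words by the following rule. Suppose $\omega$ is
admissible and contains $j-1$ letters of type $\psi$. If
$u(\omega)\geq(D-1)L_j$, then its only admissible extension by one letter is
$\omega\psi_j$. Otherwise its extensions are
$\omega\varphi_1,\ldots,\omega\varphi_M$.

Since $u\geq|\alpha|\tau$, every infinite admissible sequence contains all
the $\psi_j$, and only finitely many admissible words end in a given
$\psi_j$. Let $R_1=1$. For $j\geq2$ let $R_j$ be one plus the maximum of $u$
over the admissible words ending in $\psi_{j-1}$. This number depends only
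on $\psi_1,\ldots,\psi_{j-1}$. Passing inductively to a subsequence of
$\{\psi_j\}$, we may assume
\begin{equation}\label{lacunary}
L_j\geq jR_j.
\end{equation}
Then each $\psi_j$ is immediately preceded by a letter of type $\varphi$.
Appending such a letter changes $u$ by a bounded amount. Hence
\begin{equation}\label{stop}
u(\omega)=(D-1)L_j+O(1)\quad\text{if $\omega\psi_j$ is admissible.}
\end{equation}
Let $Z$ be the intersection over $n$ of the unions of the sets
$g_\omega(\overline\Delta)$, with $\omega$ admissible of length $n$. These
sets meet $J$ and their diameters tend to zero. So $Z$ is a Cantor subset of
$J$, and $Z\subset J'$ by \eqref{koebe}.

We first compute the lower exponent. Let $x\in Z$, let $\omega\psi_j$ be an
initial word of its coding, and write $\tau=\tau(\omega)$. By \eqref{koebe}
and \eqref{stop},
$$\log\der{\tau}{x}=\alpha\tau+(D-1)L_j+O(1).$$
Lemma \ref{connect}(b) gives $\log\der{\tau+p}{x}\leq\alpha\tau+O(1)$, and
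so $\lo(x)\leq\alpha$. For fixed $\eta>0$ and $0\leq i\leq p_j$, Lemma
\ref{connect}(c) gives
$$\log\der{\tau+i}{x}\geq\alpha\tau-\eta i-O(1)
\geq(\alpha-\eta)(\tau+i)-O(1).$$
Any other time $n$ falls within a letter of type $\varphi$, and then
$\log\der{n}{x}\geq-O(1)$ by \eqref{koebe}. Hence $\lo(x)=\alpha$.

We now estimate the dimension. Let $k(\omega)$ be the number of letters of
type $\varphi$ in $\omega$. Let $\nu$ be the probability measure on $Z$ with
$\nu(g_\omega(\overline\Delta))=M^{-k(\omega)}$ for admissible $\omega$.
Write $\chi_1=\chi(\mu)+\varepsilon$. Suppose the last letter of type $\psi$
in $\omega$ is $\psi_j$. The initial word ending in $\psi_{j-1}$ has
$\sigma\leq u\leq R_j$. So \eqref{katok}, \eqref{koebe}, \eqref{stop} and
Lemma \ref{connect}(a) give
\begin{align*}
(D-1)L_j&\leq R_j+k(\omega)q(\chi_1-\alpha)+O(1),\\
\sigma(\omega)&\leq R_j+k(\omega)q\chi_1+L_j+O(1).
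\end{align*}
By \eqref{lacunary}, as the length of $\omega$ tends to infinity,
\begin{equation}\label{size}
\sigma(\omega)\leq(1+o(1))\,k(\omega)q\,\frac{D\chi_1-\alpha}{D-1}.
\end{equation}

For $x\in Z$ and small $\rho>0$, let $\omega$ be the longest admissible word
with $Z\cap B(x,\rho)\subset g_\omega(\overline\Delta)$. Its length tends to
infinity as $\rho\to0$. The disc $B(x,\rho)$ meets the images under
$g_\omega$ of two of the disjoint compact sets
$\varphi_i(\overline\Delta)$. By Koebe's theorem,
$\rho\geq C^{-1}e^{-\sigma(\omega)}$. Also
$\nu(B(x,\rho))\leq M^{-k(\omega)}$. From \eqref{katok} and \eqref{size},
$$\liminf_{\rho\to0}\frac{\log\nu(B(x,\rho))}{\log\rho}
\geq\frac{(D-1)(h(\mu)-\varepsilon)}{D\chi_1-\alpha}.$$
The mass distribution principle completes the proof.
\end{proof}

\section{Proofs of the theorems}
Theorems A, B, C and D are proved in Sect.\ref{pa}, \ref{pb}, \ref{pc} and
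\ref{pd} respectively. The countable set $J\setminus J'$ affects neither
area nor dimension, and we disregard it.

\subsection{Exponents of Lebesgue typical points}\label{pa}

\begin{proof}[Proof of Theorem A]
We have $E(\theta,b)\subset E(1,b)$ for $\theta\geq1$. By Lemma
\ref{incl}(a) and (b), a point of $J'$ which has $\lo<0$ or is not slowly
recurrent lies in $\bigcup_{j\geq1}E(1,1/j)$. By Lemma \ref{Edim}, each of
these sets has dimension at most $s_{1/j}<t_0\leq2$, and hence zero area.

Let $J\neq\CC$. By (P3) and Lemma \ref{noncon}, almost every $x\in J$
satisfies $(1/n)\log A_n(x)\to0$. Lemma \ref{incl}(c) gives $\chi(x)=0$.
\end{proof}

\subsection{Exponents of non-conical points}\label{pb}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{incl}(c), a non-conical point of $J'\setminus\mathcal L(0)$
belongs to the set in Lemma \ref{noncon}, which has Hausdorff dimension
zero. The formula for $\dim_HJ$ follows from this and (P3).
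\end{proof}

\subsection{Upper estimates for negative exponents}\label{pc}

\begin{proof}[Proof of Theorem C(a) and (b)]
If $D=1$, then the sets in question are empty by Lemma \ref{incl}(a). Let
$D\geq2$. By Lemma \ref{incl}(a) and Lemma \ref{Edim},
$$\dim_H\{x\in J\colon\lo(x)\leq\alpha\}\leq(1-1/D)s_b
\quad\text{for }0<b<|\alpha|/D.$$
Letting $b\to|\alpha|/D$ and using \eqref{Fs} gives (a). Since
$F(\alpha)\leq(1-1/D)t_0$, taking the union over $\alpha=-1/j$, $j\geq1$,
gives (b).
\end{proof}

\begin{proof}[Proof of Theorem C(c)]
The points of $J'$ with $\up<0$ are covered by the sets
$$X_j=\{x\in J'\colon\der{n}{x}\leq je^{-n/j}\text{ for every }n\geq0\},
\quad j\geq1.$$
It suffices to show that each $X_j$ has upper box dimension zero. Put
$b=1/(2jD)$. By Proposition \ref{key} with $\varepsilon=1/(4j)$, there is
$n_0$ such that $A_n(x)\geq e^{bn}$ for all $x\in X_j$ and $n\geq n_0$.

Let $n\geq n_0$. By Lemma \ref{net}, each $x\in X_j$ is within $e^{-bn}$ of
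a point $w\in f^{-k}Y_n$ with $k<n$ and $H_{k+1}(w)\leq2j$. Since
$P(2)\leq0$, Lemma \ref{sum} with $s=2$ shows that for any $\varepsilon>0$
there are at most $Cn^4e^{\varepsilon n}$ such points. This holds for every
$n\geq n_0$, so the upper box dimension of $X_j$ is at most
$\varepsilon/b$. Now let $\varepsilon\to0$.
\end{proof}

\subsection{Formula for the negative spectrum}\label{pd}

\begin{proof}[Proof of Theorem D]
The upper estimate is Theorem C(a). For the lower estimate, let
$\varepsilon\to0$ in Lemma \ref{lower}. This gives
$$\dim_H\{x\in J\colon\lo(x)=\alpha\}\geq
\frac{(D-1)h(\mu)}{D\chi(\mu)-\alpha}$$
for every ergodic $\mu\in\mathcal M$ with $h(\mu)>0$. By the ergodic
decomposition, the supremum of the right-hand side over these measures is
$F(\alpha)$. Finally, \eqref{Fs} shows that $F(\alpha)\to(1-1/D)t_0$ as
$\alpha\to0$, so equality holds in Theorem C(b).
\end{proof}

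\begin{thebibliography}{99}

\bibitem{AviLyu22} A. Avila and M. Lyubich, \emph{Lebesgue measure of
Feigenbaum Julia sets}, Ann. of Math. \textbf{195} (2022), 1--88.

\bibitem{BufChe12} X. Buff and A. Ch\'eritat, \emph{Quadratic Julia sets
with positive area}, Ann. of Math. \textbf{176} (2012), 673--746.

\bibitem{DPU96} M. Denker, F. Przytycki and M. Urba\'nski, \emph{On the
transfer operator for rational functions on the Riemann sphere}, Ergodic
Theory Dynam. Systems \textbf{16} (1996), 255--266.

\bibitem{GPR10} K. Gelfert, F. Przytycki and M. Rams, \emph{On the Lyapunov
spectrum for rational maps}, Math. Ann. \textbf{348} (2010), 965--1004;
arXiv:0809.3363.

\bibitem{GPRR13} K. Gelfert, F. Przytycki, M. Rams and J. Rivera-Letelier,
\emph{Lyapunov spectrum for exceptional rational maps}, Ann. Acad. Sci.
Fenn. Math. \textbf{38} (2013), 631--656.

\bibitem{HilVel95} R. Hill and S. Velani, \emph{The ergodic theory of
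shrinking targets}, Invent. Math. \textbf{119} (1995), 175--198.

\bibitem{Ji26} H. Ji, \emph{Shrinking target problems for non-uniformly
hyperbolic rational maps}, arXiv:2611.38653.

\bibitem{LPS16} G. Levin, F. Przytycki and W. Shen, \emph{The Lyapunov
exponent of holomorphic maps}, Invent. Math. \textbf{205} (2016), 363--382.

\bibitem{LyuMin97} M. Lyubich and Y. Minsky, \emph{Laminations in
holomorphic dynamics}, J. Differential Geom. \textbf{47} (1997), 17--94.

\bibitem{McM00} C. McMullen, \emph{Hausdorff dimension and conformal
dynamics II: Geometrically finite rational maps}, Comment. Math. Helv.
\textbf{75} (2000), 535--593.

\bibitem{Prz93} F. Przytycki, \emph{Lyapunov characteristic exponents are
nonnegative}, Proc. Amer. Math. Soc. \textbf{119} (1993), 309--317.

\bibitem{Prz99} F. Przytycki, \emph{Conical limit set and Poincar\'e
exponent for iterations of rational functions}, Trans. Amer. Math. Soc.
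\textbf{351} (1999), 2081--2099.

\bibitem{PRS03} F. Przytycki, J. Rivera-Letelier and S. Smirnov,
\emph{Equivalence and topological invariance of conditions for non-uniform
hyperbolicity in the iteration of rational maps}, Invent. Math.
\textbf{151} (2003), 29--63.

\bibitem{PRS04} F. Przytycki, J. Rivera-Letelier and S. Smirnov,
\emph{Equality of pressures for rational functions}, Ergodic Theory Dynam.
Systems \textbf{24} (2004), 891--914.

\bibitem{PU10} F. Przytycki and M. Urba\'nski, \emph{Conformal Fractals:
Ergodic Theory Methods}, London Math. Soc. Lecture Note Ser. 371, Cambridge
University Press, 2010.

\bibitem{Tak14} H. Takahasi, \emph{Lyapunov spectrum for H\'enon-like maps
at the first bifurcation}, arXiv:1405.1813.

\bibitem{Wei20} I. O. Weinstein, \emph{On the pointwise Lyapunov exponent of
holomorphic maps}, arXiv:2008.09792.

\end{thebibliography}

\end{document}
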